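\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Q{{\mathbf Q}}
\newcommand\Z{{\mathbf Z}}
\newcommand\R{{\mathbf R}}
\newcommand\C{{\mathbf C}}
\newcommand\LL{{\mathbb L}}
\newcommand\VV{{\mathbb V}}
\newcommand\HH{{\mathfrak H}}
\newcommand\rB{{\mathrm B}}
\newcommand\dR{{\mathrm{dR}}}
\newcommand\Sym{\mathrm{Sym}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\pr{\mathrm{pr}}
\newcommand\res{\mathrm{res}}
\newcommand\diag{\mathrm{diag}}
\newcommand\im{\operatorname{Im}}
\newcommand\ov{\overline}

\begin{document}
\title[Beilinson's conjecture for triple products]
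{On Beilinson's conjecture for triple products of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the regulator formula predicted by Beilinson for the triple product L-function of three elliptic newforms, at every integer in the half-plane of absolute convergence where the Deligne cohomology has rank one. The levels and characters are arbitrary, and the formula holds up to a factor in the coefficient field. The classes are extensions of Nori motives over $\Q$. They are cut out by Klingen Eisenstein series from the cohomology of a Siegel threefold relative to a product of two modular curves.
\end{abstract}
\maketitle

\section{Introduction}
Let $f,g,h$ be normalized cuspidal newforms of weights $k\geq l\geq m\geq 2$ and characters $\chi_f,\chi_g,\chi_h$, and let $K$ be the number field generated by their Fourier coefficients. The motive
\[
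M=M(f)\otimes M(g)\otimes M(h)
\]
has rank eight over $K$ and weight $w=k+l+m-3$. Its L-function
\[
L(M,s)=\bigl(L(f^\sigma\times g^\sigma\times h^\sigma,s)\bigr)_{\sigma\colon K\to\C}
\]
is Garrett's triple product L-function (\cite{Ga}). Critical values of this function were studied by Garrett--Harris (\cite{GH}) and Harris--Kudla (\cite{HK}), among others, and Gross--Kudla (\cite{GK}) conjectured a formula for its central derivative in terms of diagonal cycles. Our purpose is to prove Beilinson's formula (\cite{Be}) for the non-critical values whose regulator is a determinant of size one.

Let $n>w/2+1$ be an integer. The regulator of an extension of mixed motives over $\Q$
\begin{equation}\label{ext}
0\to M(n)\to\widetilde M\to K(0)\to 0
\end{equation}
lies in the Deligne cohomology
\[
\mathcal H=\mathrm{Coker}\bigl(M(n)_\rB^+\otimes\R\to (M(n)_\dR/F^0)\otimes\R\bigr).
\]
The Hodge filtration of $M$ jumps at $0$, $m-1$, $l-1$, $k-1$, $l+m-2$, $k+m-2$, $k+l-2$ and $w$. Hence $\mathcal H$ has rank one over $K\otimes\R$ if and only if
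\begin{equation}\label{range}
\max(k,\,l+m-1)\leq n\leq k+m-2.
\end{equation}
In this case $\widetilde M_\rB^+$ and $\widetilde M_\dR/F^0$ both have dimension five. We write $c^+(\widetilde M)\in K\otimes\C$ for the determinant, in $K$-bases, of the period map between them. It is the coordinate of the regulator of (\ref{ext}) with respect to Deligne's $K$-structure $\det(M(n)_\dR/F^0)\otimes\det(M(n)^+_\rB)^{-1}$ of $\mathcal H$. Beilinson's conjecture, in its formulation by mixed motives (\cite{Sch91}, \cite{Ne}), predicts an extension for which this coordinate is $L(M,n)$.

\begin{theorem}\label{main}
Let $n>w/2+1$ be an integer satisfying $(\ref{range})$. Then there exists an extension $(\ref{ext})$ of Nori motives over $\Q$ with coefficients in $K$ such that
\[
c^+(\widetilde M)\in K^\times\cdot L(M,n).
\]
In particular, the regulator of $\widetilde M$ generates $\mathcal H$ over $K\otimes\R$.
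\end{theorem}

The condition $n>w/2+1$ removes from (\ref{range}) only the near-central point $n=k=l+m-1$. For example, the theorem applies to $L(\Delta\times E_1\times E_2,12)$ for any two elliptic curves over $\Q$, and to $n=23,24,25,26$ in weights $(16,12,12)$.

\begin{corollary}\label{cor}
Let $n$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(1)] The number $L(f\times g\times h,n)$ belongs to $\mathcal P[1/\pi]$, where $\mathcal P$ is the ring of periods of Kontsevich and Zagier.
\item[(2)] If $g=h$, then Theorem~\ref{main} also holds with $M(f)\otimes\Sym^2M(g)$ in place of $M$.
\end{itemize}
\end{corollary}

Theorem~\ref{main} is the existence part of the conjecture. We do not bound the rank of the motivic extension group, and we do not lift our classes to algebraic K-theory. For their ramification, see Remark~\ref{integral}.

For the product of two modular forms, the regulator formula in rank one is due to Beilinson in weight two (\cite{Be}); see Brunault--Chida (\cite{BC}) and Kings--Loeffler--Zerbes (\cite{KLZ}) for higher weights. For three cusp forms without complex multiplication, we know of no earlier regulator formula at any non-critical integer other than the centre.

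The construction of mixed motives from Eisenstein cohomology goes back to Anderson and Harder (\cite{Harder}). The work closest to ours is that of Sangiovanni Vincentelli and Skinner (see the account in \cite[Section 1.1]{HKM}). They obtain an Euler system for the adjoint of a modular form from Eisenstein classes and the relative cohomology of the pair of Shimura varieties attached to $\mathrm{SO}(2,2)\subset\mathrm{SO}(3,2)$. We use the same pair, with the Klingen Eisenstein series of a third cusp form. We read off the real extension class as a matrix coefficient of the infinite Frobenius, and compute it by pairing a single-valued primitive with cusp forms. Sakugawa uses this technique for fundamental groups of affine curves in \cite[Sections 4 and 5]{Sa}. The resulting integral is of the type introduced by Gelbart and Piatetski-Shapiro for $\mathrm{SO}(4)\times\mathrm{GL}(2)$ (\cite[Part B]{GPSR}). The key point is that the primitive has a closed formula (Definition~\ref{seed}), which reduces the archimedean integral to beta integrals in all weights.

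In Section 2, we express $c^+(\widetilde M)$ by a single matrix coefficient. Section 3 introduces the Eisenstein series and its primitive. In Section 4, we construct the extension and write the matrix coefficient as an integral, which is evaluated in Section 5. The proofs of Theorem~\ref{main} and Corollary~\ref{cor} are completed in Section 6.

\subsection*{Notation}
We fix $n$ as in Theorem~\ref{main} and put
\[
a=k-3,\qquad t=n+1-l-m,\qquad b=t+n-k=2n-w-2,
\]
\[
r_1=k+l-2-n,\qquad r_2=k+m-2-n.
\]
Our hypotheses say that $b\geq1$, $0\leq t\leq b$ and $r_1,r_2\geq 0$. Note that $r_1+r_2=a-b$. We fix $N=N_0^3$, where $N_0>1$ is a common multiple of the three levels.

For $x,y\in K\otimes\C$, we write $x\sim y$ if $x\in K^\times y$. Computations over $\C$ are made for each embedding $\sigma\colon K\to\C$, and we then write $f$ for $f^\sigma$. The corresponding complex realization of a motive $H$ is $H_\sigma$. The infinite Frobenius $F_\infty$ acts $\C$-linearly on $H_\sigma$ and exchanges the Hodge filtration $F^\bullet$ with its conjugate $\ov F{}^\bullet$. The Gauss sum of $\chi$ is $G(\chi)$, and $B(\cdot,\cdot)$ is Euler's beta function.

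\section{Motives of modular forms and their periods}
By a motive we mean a Nori motive over $\Q$. Motives form an abelian tensor category with exact and faithful realization functors. They carry a weight filtration compatible with the realizations, and pure motives are semisimple (\cite{Ar}, \cite[Section 10.2]{HM}). Their derived category receives a functor from Voevodsky's category (\cite[Section 10.1]{HM}). In particular, proper push-forwards, residues and products with Chern classes are morphisms of motives.

\subsection{Modular motives}\label{modmot}
Let $Y$ be the curve over $\Q$ classifying elliptic curves with an embedding of $\mu_N$, so that $Y(\C)=\Gamma_1(N)\backslash\HH$. Let $\mathcal E\to Y$ be the universal curve and $\LL_Y$ its relative $H^1$. Let $\xi$ be the class of $d\zeta$ on $\C/(\Z+\Z\tau)$. For a modular form $\phi$ of weight $\kappa$, put
\[
\omega(\phi)=(2\pi i)^{\kappa-1}\phi(\tau)\,d\tau\otimes\xi^{\kappa-2}.
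\]
This is a logarithmic form on $\mathcal E^{\kappa-2}$, defined over the field of Fourier coefficients of $\phi$. We write $\phi^*$ for the form with complex conjugate coefficients.

Let $\phi$ be one of our newforms or its conjugate. For this model of $Y$, the motive $M(\phi)$ with L-function $L(\phi,s)$ is the summand of $H^1(Y,\Sym^{\kappa-2}\LL_Y)\otimes K$ such that $M(\phi)_\sigma$ has the basis
\[
\omega(\phi^*),\qquad F_\infty\omega(\phi^*)=\ov{\omega(\phi)}
\]
(\cite[Section 7]{De79}, \cite{Sch90}). The trace to the level of $\phi$ and a Hecke projector give a projection onto $M(\phi)$, which is orthogonal for the Petersson product. Put
\[
\Pi_\phi=(4\pi)^{\kappa-1}\int_{Y(\C)}|\phi|^2y^{\kappa-2}\,dx\,dy.
\]
After a rational scaling, the Poincar\'e pairing $M(\phi)\otimes M(\phi^*)\to K(1-\kappa)$ satisfies
\begin{equation}\label{pairing}
\langle\ov{\omega(\phi)},\omega(\phi)\rangle=\Pi_\phi,\qquad \langle\omega(\phi^*),\omega(\phi)\rangle=0.
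\end{equation}
Choose $K$-bases $\gamma_\phi^\pm=\Omega_\phi^\pm(\omega(\phi^*)\pm\ov{\omega(\phi)})$ of $M(\phi)_\rB^\pm$.

\begin{lemma}\label{periods}
The vector $\Pi_\phi^{-1}\ov{\omega(\phi)}$ is a $K$-basis of $M(\phi)_\dR/F^1$, and
\[
\Omega_\phi^+\Omega_\phi^-\sim(2\pi i)^{1-\kappa}G(\chi_\phi)\Pi_\phi^{-1}.
\]
\end{lemma}
\begin{proof}
The first assertion follows from (\ref{pairing}). It shows that the determinant of $\gamma_\phi^+,\gamma_\phi^-$ in a de Rham basis is $\sim\Omega_\phi^+\Omega_\phi^-\Pi_\phi$. This is the period of $\det M(\phi)$, which is $\sim(2\pi i)^{1-\kappa}G(\chi_\phi)$ by \cite[Sections 6 and 7]{De79}.
\end{proof}

\subsection{The period of an extension}
Put
\[
P=M(f^*)(-b-1),\qquad Q=M(g)\otimes M(h)(-t).
\]
By duality, the internal Hom from $P$ to $Q$ is $M(k+b-t)=M(n)$. Thus an extension
\begin{equation}\label{extX}
0\to Q\to X\to P\to0
\end{equation}
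gives an extension (\ref{ext}), in which $\widetilde M\subset\underline{\mathrm{Hom}}(P,X)$ consists of the lifts of scalars.

The vector $\omega(f)\in P_\sigma$ has Hodge type $(a+b+3,b+1)$. The vector $\omega_{g,h}=\omega(g^*)\otimes\omega(h^*)$ spans the part of $Q_\sigma$ of type $(n-1,t)$.

\begin{definition}\label{defR}
Choose lifts $x\in F^{a+b+3}X_\sigma$ and $x'\in\ov F{}^{b+1}X_\sigma$ of $\omega(f)$. We define $R(X)\in K\otimes\C$ by taking as its $\sigma$-component the coefficient of $\omega_{g,h}$ in the Hodge decomposition of $x-x'\in Q_\sigma$.
\end{definition}
This is independent of the lifts, because $n-1<a+b+3$ and $t<b+1$.

\begin{proposition}\label{cplus}
We have
\[
c^+(\widetilde M)\sim(2\pi i)^{2b+4}\,G(\chi_f\chi_g\chi_h)^2\,\Pi_f\Pi_g\Pi_h\,R(X).
\]
\end{proposition}
\begin{proof}
For $\epsilon\in\{0,1\}^3$, let $x_\epsilon\in M(n)_\sigma$ be the tensor whose factor at $\phi=f,g,h$ is $\omega(\phi^*)$ or $\ov{\omega(\phi)}$, according as the corresponding entry of $\epsilon$ is $1$ or $0$. Then $F_\infty x_\epsilon=(-1)^nx_{111-\epsilon}$. By (\ref{range}), $F^0$ is spanned by $x_{111},x_{110},x_{101}$. We use the other five vectors as a basis of $M(n)_\sigma/F^0=\widetilde M_\sigma/F^0$. By Lemma~\ref{periods}, a de Rham $K$-basis has determinant $\Pi_f^{-4}\Pi_g^{-3}\Pi_h^{-3}$ in this basis.

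A $K$-basis of $M(n)_\rB^+$ consists of the four tensors $(2\pi i)^n\gamma_f^\pm\otimes\gamma_g^\pm\otimes\gamma_h^\pm$ whose signs have product $(-1)^n$. Each $\gamma_\phi^\pm$ occurs twice. Hence their exterior product is a non-zero rational multiple of
\[
(2\pi i)^{4n}\prod_\phi(\Omega_\phi^+\Omega_\phi^-)^2\bigwedge_{\epsilon=000,\,001,\,010,\,100}(1+F_\infty)x_\epsilon .
\]
The fifth basis vector of $\widetilde M_\rB^+$ is a lift of $1$, and we need it only modulo $F^0+M(n)_\sigma^+$. Let $e\in F^0\widetilde M_\sigma$ be a lift of $1$, and put $y=(1-F_\infty)e$. The fifth vector is congruent to $\frac12(1+F_\infty)e$, hence to $-\frac12y$. Now $y$ is a combination of the vectors $(1-F_\infty)x_\epsilon\equiv2x_\epsilon$ with $\epsilon=111,110,101,011$. Therefore $\frac12y\equiv\mu x_{011}$, where $\mu$ is the coefficient of $x_{011}$ in $y$. We obtain
\begin{align*}
c^+(\widetilde M)&\sim\mu\,(2\pi i)^{4n}\,\Pi_f^4\Pi_g^3\Pi_h^3\prod_\phi(\Omega_\phi^+\Omega_\phi^-)^2\\
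&\sim\mu\,(2\pi i)^{4n-2w}\,G(\chi_f\chi_g\chi_h)^2\,\Pi_f^2\Pi_g\Pi_h.
\end{align*}
Finally, $e$ and $F_\infty e$ are sections of (\ref{extX}) preserving $F^\bullet$ and $\ov F{}^\bullet$, respectively. So $R(X)$ is the coefficient of $\omega_{g,h}$ in $y(\omega(f))$, which is $\mu\Pi_f$ by (\ref{pairing}).
\end{proof}

\section{A primitive of the Klingen Eisenstein series}
In this section, we attach to $f$ two closed three-forms of different Hodge types on a Siegel threefold, together with a primitive of their difference.

\subsection{The Siegel threefold}
Let $\Gamma$ be the group of matrices $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Sp_4(\Z)$ with $C\equiv0$ and $A\equiv D\equiv1$ modulo $N$. It is neat, since $(\gamma-1)^2\equiv0\bmod N_0^3$ for $\gamma\in\Gamma$. Let $S$ be the variety over $\Q$ classifying principally polarized abelian surfaces with an isotropic embedding of $\mu_N^2$. Then $S(\C)=\Gamma\backslash\HH_2$. Let $\mathcal A\to S$ be the universal surface and $\LL$ its relative $H^1$.

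The fibre over $T=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)\in\HH_2$ is $\C^2/(\Z^2+T\Z^2)$. The classes $\xi_1,\xi_2$ of $d\zeta_1,d\zeta_2$ are
\[
\xi_1=e_1'+\tau e_1+ze_2,\qquad \xi_2=e_2'+ze_1+\tau'e_2
\]
in a flat symplectic basis $e_1',e_2',e_1,e_2$. In column notation, $\gamma^*\xi={}^t(CT+D)^{-1}\xi$ and $\gamma^*e=De-Ce'$ for $\gamma\in\Sp_4(\R)$. For $U\in\mathrm{GL}_2(\R)$, put $[U]=\diag(U,{}^tU^{-1})$.

Let
\[
\VV\subset\LL^{\otimes(a-b)}\otimes(\textstyle\bigwedge^2\LL)^{\otimes b}
\]
be the irreducible local system of highest weight $(a,b)$. Its fibres are spanned by the tensors $x^{\otimes(a-b)}\otimes(x\wedge y)^{\otimes b}$ with $x$ orthogonal to $y$. It is a variation of Hodge structure of weight $a+b$. The \emph{type} of a $\VV$-valued form is the sum of its type as a form and the Hodge type of its values. This defines filtrations $F^\bullet$ and $\ov F{}^\bullet$ on $\VV$-valued forms, and $d$ preserves them. By a \emph{Siegel modular form} we mean a closed three-form on $S(\C)$ of type $(a+b+3,0)$. This is the same as a holomorphic modular form of weight $\Sym^{a-b}\otimes\det^{b+3}$.

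\subsection{The definition}
Write $c_\phi(r)$ for the Fourier coefficients of $\phi$, and put $f^\circ=\sum_{(r,N)=1}c_f(r)q^r$. This is a $K$-linear combination of forms $f(d\tau)$ of level $N$. Put
\[
\rho=\frac{\det\im T}{\im\tau},\qquad \mathbf v(\tau')=\xi_1^{\otimes(a-b)}\otimes(\xi_1\wedge\xi_2)^{\otimes b}.
\]
In the flat basis, $\mathbf v$ is a polynomial in $\tau,z,\tau'$. We display only the last variable, which may take any complex value.

\begin{definition}\label{seed}
We define $\VV$-valued forms on $\HH_2$ by
\begin{align*}
\eta&=(2\pi i)^{a+b+3}f^\circ(\tau)\,d\tau\wedge dz\wedge d\tau'\otimes\mathbf v(\tau'),\\
\beta&=(2\pi i)^{a+b+3}f^\circ(\tau)\,d\tau\wedge dz\otimes\int_{\tau'-2i\rho}^{\tau'}\mathbf v(\lambda)\,d\lambda,\qquad \eta'=\eta-d\beta.
\end{align*}
\end{definition}

\begin{lemma}\label{types}
The form $\eta$ is closed of type $(a+b+3,0)$, and $\eta'$ has type $(a+2,b+1)$.
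\end{lemma}
\begin{proof}
The first assertion is clear. Put $\tau''=\tau'-2i\rho=\ov{\tau'}+2i(\im z)^2/\im\tau$. The integrand in $\beta$ is holomorphic in $\tau$ and $z$, so only the end points contribute to $d\beta$. Thus
\[
\eta'=(2\pi i)^{a+b+3}f^\circ(\tau)\,d\tau\wedge dz\wedge d\tau''\otimes\mathbf v(\tau'').
\]
Since $\partial\tau''/\partial\tau'=0$, the form $d\tau\wedge dz\wedge d\tau''$ has type $(2,1)$. Put $\theta=\xi_2-(\im z/\im\tau)\xi_1$. Then $\theta-\ov\theta=2i\rho e_2$, and hence $\xi_1\wedge(\xi_2-2i\rho e_2)=\xi_1\wedge\ov\theta$. It follows that $\mathbf v(\tau'')$ has type $(a,b)$.
\end{proof}

\subsection{Eisenstein series}
Let $J\subset\Sp_4$ be the Jacobi group, which consists of the matrices with last row $(0,0,0,1)$. An element of $J(\R)$ acts on $\tau$ through its image $\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)$ in $\SL_2(\R)$. It fixes $e_2$ and $\rho$. It multiplies $\xi_1$ and $\xi_1\wedge\xi_2$ by $(c\tau+d)^{-1}$, and it multiplies $d\tau\wedge dz$ and $d\tau\wedge dz\wedge d\tau'$ by $(c\tau+d)^{-3}$.

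Call a form $\alpha=f^\circ(\tau)\alpha_0$ \emph{admissible} if $J(\R)$ multiplies $\alpha_0$ by $(c\tau+d)^{-k}$ and $[\diag(1,r)]$ multiplies $\alpha_0$ by $r^{b+3}$ for $r>0$. The forms $\eta,\beta,\eta'$ are admissible, and so are their products with $d\rho/\rho$. For admissible $\alpha$, put
\[
E(\alpha,s)=\sum_{\gamma\in(\Gamma\cap J)\backslash\Gamma}\gamma^*(\rho^s\alpha).
\]

We also recall the Siegel operator. The Fourier expansion of a Siegel modular form is supported on positive semidefinite matrices, so its part which is constant in $\tau'$ has coefficients depending only on $\tau$. By invariance under the unipotent radical of $\Gamma\cap J$, this part has the shape
\begin{equation}\label{siegelop}
(2\pi i)^{a+b+3}\phi(\tau)\,d\tau\wedge dz\wedge d\tau'\otimes\mathbf v(\tau'),
\end{equation}
with $\phi$ modular of weight $k$. This is the constant term at the standard one-dimensional cusp. The other one-dimensional cusps are treated by conjugation. A form is cuspidal if all these constant terms vanish.

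\begin{proposition}\label{eis}
For admissible $\alpha$, the series $E(\alpha,s)$ converges for $b+2\mathrm{Re}(s)>1$, and it continues holomorphically to $s=0$. Together with its derivatives, it has moderate growth, locally uniformly in $s$. The forms $E(\alpha)=E(\alpha,0)$ have the following properties.
\begin{itemize}
\item[(1)] $E(\eta)$ is a Siegel modular form, $E(\eta')$ has type $(a+2,b+1)$, and $dE(\beta)=E(\eta)-E(\eta')$.
\item[(2)] The constant term of $E(\eta)$ is $\eta$ at the standard one-dimensional cusp, and is zero at the other ones.
\item[(3)] For $p\nmid N$, $E(\eta)$ is a sum of eigenforms whose spin Hecke polynomials at $p$ have as roots only $p$-Weil numbers of weights $a+2$ and $a+2b+4$.
\end{itemize}
\end{proposition}
\begin{proof}
Lift the forms to $\mathrm{GSp}_4(\mathbf A)$. By admissibility, the components of $E(\alpha,s)$ are finite sums of Eisenstein series induced from cuspidal data $\chi|\cdot|^\nu\otimes\pi$ on the Klingen parabolic subgroup. Here $\chi$ is a Dirichlet character, $\pi$ is a finite order twist of the unitary representation attached to $f$, and
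\[
\nu=b+1+2s,
\]
because the modulus character takes the value $r^4$ at $[\diag(1,r)]$. We use the general theory in \cite[II.1, IV.1]{MW}. Such a series converges for $\mathrm{Re}(\nu)>2$ and continues meromorphically as a family of automorphic forms. Its constant term is the sum of the inducing section and its image under the intertwining operator, and the series is holomorphic wherever this image is. Outside a finite set $\Sigma$ of places, the operator is multiplication by
\[
L^\Sigma(\nu,\mathrm{Ad}\,\pi\otimes\chi)/L^\Sigma(\nu+1,\mathrm{Ad}\,\pi\otimes\chi)
\]
(\cite{La}). All local components of $\pi$ are tempered. Hence these Euler products converge absolutely for $\mathrm{Re}(\nu)>1$, and the local intertwining integrals converge for $\mathrm{Re}(\nu)>0$. Since $b+1\geq2$, we obtain holomorphy at $s=0$.

For $\alpha=\eta,\beta$, we have $dE(\alpha,s)=E(d\alpha,s)+sE(\rho^{-1}d\rho\wedge\alpha,s)$. Setting $s=0$ and using Lemma~\ref{types}, we obtain (1).

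At $s=0$, the element $[\diag(1,r)]$ acts on the two summands of the constant term by $r^{2+(b+1)}$ and $r^{2-(b+1)}$. It acts on (\ref{siegelop}) by $r^{b+3}$. So the second summand vanishes for $E(\eta)$ at every one-dimensional cusp. The inducing section is supported at the standard cusp, which proves (2).

Let $\alpha_p,\alpha_p'$ be the roots of the Hecke polynomial of $f$. They have weight $k-1=a+2$. We normalize the Hecke operators by letting isogenies act on $\VV$ by pull-back. Up to roots of unity, the spin parameters of the induced representation at $\nu=b+1$ are then $\alpha_p$, $\alpha_p'$, $p^{b+1}\alpha_p$, $p^{b+1}\alpha_p'$. This proves (3).
\end{proof}

\section{The extension and its matrix coefficient}
In this section, we realize $P$ in the cohomology of $S$ and construct an extension (\ref{extX}).

\subsection{Relative cohomology}
Put $Z=Y\times Y$ and $U_0=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. We embed $Z$ in $S$ by
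\[
(z_1,z_2)\mapsto[U_0]\cdot\diag(z_1,z_2).
\]
This map takes the product of two elliptic curves and changes the level structure by an automorphism of $\mu_N^2$. It is a closed immersion defined over $\Q$. We identify $\HH\times\HH$ with the diagonal matrices in $\HH_2$. The restriction of a form $\alpha$ to $Z$ is then the restriction of $[U_0]^*\alpha$ to $\HH\times\HH$.

We write $H^j(S)$, $H^j(Z)$ and $H^j(S,Z)$ for cohomology with coefficients in $\VV$. These groups are motives. Indeed, by Weyl's construction, they are cut out of the cohomology of the fibre power $\mathcal A^a$, of $\mathcal A^a|_Z$, and of this pair, in degree $j+a+b$, by projectors built from homomorphisms of abelian schemes and the polarization. As $Z$ is an affine surface, we have an exact sequence of motives
\begin{equation}\label{les}
H^2(S)\to H^2(Z)\to H^3(S,Z)\to H^3(S)\to0.
\end{equation}

Let $A^\bullet(S)$ and $A^\bullet(Z)$ be the complexes of smooth $\VV$-valued forms which have moderate growth together with all their derivatives. We use two known facts.
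\begin{itemize}
\item[(H1)] These complexes, and the cone of the restriction map between them, compute the groups in (\ref{les}) with the filtrations $F^\bullet$ and $\ov F{}^\bullet$. The differentials are strict for each filtration.
\item[(H2)] $F^{a+b+3}H^3(S)_\C$ is the space of Siegel modular forms, and $\mathrm{gr}_F^jH^2(S)_\C=0$ unless $j\in\{0,b+1,a+2\}$.
\end{itemize}
Fact (H2) is a case of the BGG decomposition \cite[Chapter VI, Theorem 5.5]{FC}. For (H1), choose toroidal compactifications to which $Z\to S$ extends. The Hodge filtrations are computed by the logarithmic de Rham complexes of the canonical extensions, and their spectral sequences degenerate at $E_1$ (\cite[Chapter VI]{FC}). The Dolbeault complex with moderate growth is a fine resolution of the canonical extension of an automorphic vector bundle (\cite{Harris}, \cite[Sections 2 and 3]{Su}). Applying this on $\mathrm{gr}_F$, we see that the inclusion of the logarithmic complex in the complex with moderate growth is a filtered quasi-isomorphism. It commutes with restriction to $Z$. The assertion for $\ov F{}^\bullet$ follows by complex conjugation.

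\subsection{The Eisenstein submotive}
\begin{proposition}\label{submotive}
There is a morphism of motives $\iota\colon P\to H^3(S)\otimes K$ which sends $\omega(f)$ to the class of $E(\eta)$ for every $\sigma$.
\end{proposition}
\begin{proof}
We first find a pure submotive containing $E(\eta)$. Choose a large prime $p$, so that the Frobenius eigenvalues at $p$ on the $\ell$-adic realization of $\mathrm{gr}^W_jH^3(S)$ have weight $j$ for all $j$. Let $H_0\subset H^3(S)$ be the sum of the generalized eigenspaces of the Hecke algebra at $p$ whose eigenvalues satisfy the condition in Proposition~\ref{eis} (3). This condition is Galois stable, so $H_0$ is a submotive. By the congruence relation \cite[Chapter VII, Section 4]{FC}, the spin Hecke polynomial annihilates Frobenius on $H^3(S)$. Hence the only possible weights of $H_0$ are $a+2$ and $a+2b+4$. Since $\mathcal A^a$ is smooth, the weights of $H^3(S)$ are at least $a+b+3$. Thus $H_0$ is pure of weight $a+2b+4$, and in particular semisimple.

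Next we define residues. Let $S^+\supset S$ be the smooth partial compactification by degenerations of torus rank one, and let $\mathcal G\to S^+$ be the semi-abelian scheme extending $\mathcal A$ (\cite[Chapter IV]{FC}). The boundary is smooth, with one geometric component for each one-dimensional cusp. Write it as $D\sqcup D'$, where $D$ is the component $e^{2\pi i\tau'}=0$. The variety $D$ classifies extensions of an elliptic curve by $\mathbf G_m$, together with an embedding of $\mu_N$ which remains injective in the elliptic curve; the second copy of $\mu_N$ is the one in $\mathbf G_m$. Thus $D$ is defined over $\Q$, and the extension class gives a finite surjective map $D\to\mathcal E$, with coordinates $(\tau,z)$.

Let $\mathcal E_D$ be the abelian quotient of $\mathcal G_D$, and put $W=\mathcal G_D^{a-b}\times_D\mathcal E_D^b$. Then $\mathcal G^a_D\to W$ is a $\mathbf G_m^b$-torsor, and there is a dominant map $W\to\mathcal E^{a+1}=\mathcal E^{k-2}$. The residue along $\mathcal G_D^a\subset\mathcal G^a$, followed by the $b$ residues of the torsor, gives a morphism of motives
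\[
\res\colon H^3(S)\to H^{k-1}(W,\Q)(-b-1).
\]
A Siegel modular form is a logarithmic form on $\mathcal A^a$. On such a form, $\res$ takes the constant term and removes $2\pi i\,d\tau'$ and the $b$ factors $2\pi i\,d\zeta_2$. So, with a suitable choice of sign, $\res$ sends a form with constant term (\ref{siegelop}) to the pull-back of $\omega(\phi)$. Let $H_1\subset H_0$ be the kernel of the residue along $\mathcal G^a_{D'}$. By Proposition~\ref{eis}, $E(\eta)$ lies in $H_{1,\C}$, and $\res\,E(\eta)$ is the pull-back of $\omega(f^\circ)$.

Degeneracy maps and pull-back to $W$ define a morphism
\[
j\colon P\to H^{k-1}(W,K)(-b-1)
\]
with $j(\omega(f))=\res\,E(\eta)$ for every $\sigma$. The vectors $\omega(f^\sigma)$ and their complex conjugates span $P_\rB\otimes_\Q\C$. Therefore $j(P)\subset\res(H_1\otimes K)$. By semisimplicity, there is a morphism $\iota\colon P\to H_1\otimes K$ with $\res\circ\iota=j$.

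By (H2), $\iota(\omega(f))-E(\eta)$ is a Siegel modular form, and all its residue classes above vanish. A logarithmic form whose cohomology class vanishes is zero (\cite[3.2.13]{De71}). Hence this difference is a cusp form. Its class then comes from cohomology with compact support, so it has weight $a+b+3$. Since $H_0$ is pure of a different weight, the difference is zero.
\end{proof}

\subsection{The extension}
On $Z$ we have $\LL=\LL_1\oplus\LL_2$, where $\LL_j$ comes from the $j$th factor. We define
\[
\pr\colon\VV|_Z\to\Sym^{l-2}\LL_1\otimes\Sym^{m-2}\LL_2\otimes(\textstyle\bigwedge^2\LL_1)^{\otimes t}
\]
as follows. Project $r_1$ of the factors $\LL$ to $\LL_1$, and the other $r_2$ to $\LL_2$. Project $t$ of the factors $\bigwedge^2\LL$ to $\bigwedge^2\LL_1$, and the other $b-t$ to $\LL_1\otimes\LL_2$. Then multiply, noting that $r_1+b-t=l-2$ and $r_2+b-t=m-2$. This map is induced by an algebraic correspondence. We identify $\bigwedge^2\LL_1$ with $\Q(-1)$, with de Rham generator $2\pi i\,\xi_1\wedge e_1$. Composing $\pr$ with the projections of Subsection~\ref{modmot}, we obtain a morphism of motives
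\[
q_0\colon H^2(Z)\otimes K\to Q.
\]

For a $\VV$-valued two-form $\alpha$ on $\HH\times\HH$, expand $\pr(\alpha)$ in monomials in $dz_j,d\ov z_j,\xi_j,\ov\xi_j$. Let $\{\alpha\}$ be the coefficient of
\[
(2\pi i)^{n-1}\,dz_1\wedge dz_2\otimes\xi_1^{l-2}\xi_2^{m-2}(\xi_1\wedge e_1)^t.
\]
It depends only on the component of $\alpha$ of type $(n-1,t)$. The corresponding coefficient of $\omega_{g,h}$ is $g^*(z_1)h^*(z_2)$. For $\alpha\in A^2(Z)$, put
\begin{equation}\label{functional}
I(\alpha)=\frac{(4\pi)^{l+m-2}}{\Pi_g\Pi_h}\int_{Z(\C)}\{\alpha\}\,\ov{g^*(z_1)h^*(z_2)}\,y_1^{l-2}y_2^{m-2}\,dx_1dy_1dx_2dy_2,
\end{equation}
where $z_j=x_j+iy_j$. The integral converges and vanishes on exact forms, since cusp forms decrease rapidly. If $\alpha$ is closed, $I(\alpha)$ is therefore the coefficient of $\omega_{g,h}$ in $q_0[\alpha]$.

\begin{lemma}\label{kill}
There is a morphism $q\colon H^2(Z)\otimes K\to Q$ which vanishes on the image of $H^2(S)$, and such that the coefficient of $\omega_{g,h}$ in $q[\alpha]$ is $I(\alpha)$ for all closed $\alpha$.
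\end{lemma}
\begin{proof}
If the type $(n-1,t)$ occurred in $H^2(S)$, then (H2) and Hodge symmetry would put both $n-1$ and $t$ in $\{0,b+1,a+2\}$. Since $n-1\geq a+2$ and $t\leq b\leq a$, this would force $n=k$ and $t=0$, contrary to $b\geq1$. So the image $Q'$ of $H^2(S)\otimes K$ in $Q$ has no component of this type. As $Q$ is semisimple, we can write $Q=Q'\oplus Q''$. Let $q$ be $q_0$ followed by the projection onto $Q''$.
\end{proof}

\begin{definition}
Let $X$ be the extension of $P$ by $Q$ obtained from (\ref{les}) by pulling back along $\iota$ and pushing out along $q$.
\end{definition}

\begin{theorem}\label{coefficient}
We have $R(X)=\pm I(E(\beta)|_Z)$, with a sign independent of $\sigma$.
\end{theorem}
\begin{proof}
We compute $H^\bullet(S,Z)$ by pairs $(\alpha,\delta)\in A^\bullet(S)\oplus A^{\bullet-1}(Z)$, with
\[
d(\alpha,\delta)=(d\alpha,\ \alpha|_Z-d\delta).
\]
A holomorphic three-form restricts to zero on $Z$. Hence $(E(\eta),0)$ is a cocycle, and it gives a lift of $\iota(\omega(f))$ in $F^{a+b+3}$.

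By Proposition~\ref{eis}, the form $E(\eta')|_Z=-dE(\beta)|_Z$ is exact and lies in $\ov F{}^{b+1}$. By strictness, it equals $d\delta$ for some $\delta\in\ov F{}^{b+1}A^2(Z)$. Then $(E(\eta'),\delta)$ gives a lift of $\iota(\omega(f))$ in $\ov F{}^{b+1}$. The difference of the two cocycles is
\[
(dE(\beta),-\delta)=d(E(\beta),0)-(0,\ E(\beta)|_Z+\delta).
\]
Thus $R(X)=\pm I(E(\beta)|_Z+\delta)$ by Lemma~\ref{kill}. Since $t\leq b$, the form $\delta$ has no component of type $(n-1,t)$, and so $I(\delta)=0$.
\end{proof}

\section{Unfolding the integral}
In this section, we evaluate $I(E(\beta,s)|_Z)$.

\subsection{The terms of the series}
\begin{lemma}\label{term}
Let $U\in\SL_2(\Z)$ have first row $(u,v)$. On $\HH\times\HH$, the function $[U]^*\rho$ is
\[
\rho_U=\frac{y_1y_2}{u^2y_1+v^2y_2},
\]
and we have
\[
\{[U]^*\beta\}=(-4\pi)^{t+1}B(t+1,b-t+1)\,u^{k-m}v^{k-l}\rho_U^{t+1}f^\circ(u^2z_1+v^2z_2).
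\]
\end{lemma}
\begin{proof}
Pulling back by $[U]$ and restricting to $\HH\times\HH$ has the following effect:
\begin{gather*}
\tau\mapsto u^2z_1+v^2z_2,\qquad \det\im T\mapsto y_1y_2,\qquad d\tau\wedge dz\mapsto uv\,dz_1\wedge dz_2,\\
\xi_1\mapsto u\xi_1+v\xi_2,\qquad e_2\mapsto ue_2-ve_1,\qquad \xi_1\wedge\xi_2\mapsto\xi_1\wedge\xi_2.
\end{gather*}
In the integral defining $\beta$, substitute $\lambda=\tau'-2i\rho x$ with $0\leq x\leq1$. The first $a-b$ tensor factors contribute $u^{r_1}v^{r_2}\xi_1^{r_1}\xi_2^{r_2}$. Each of the last $b$ factors becomes
\[
\xi_1\wedge\xi_2-2i\rho_Ux\,(u\xi_1+v\xi_2)\wedge(ue_2-ve_1).
\]
Its projection to $\bigwedge^2\LL_1$ is $2i\rho_Ux\,uv\,\xi_1\wedge e_1$. Its projection to $\LL_1\otimes\LL_2$ is
\[
\xi_1\xi_2-2i\rho_Ux\,(u^2\xi_1e_2+v^2e_1\xi_2).
\]
On $\HH\times\HH$ we have $e_j=(\xi_j-\ov\xi_j)/2iy_j$. So the coefficient of $\xi_1\xi_2$ in the last expression is $1-x\rho_U(u^2/y_2+v^2/y_1)=1-x$. Since $a+b+3-(n-1)=t+1$, we obtain
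\[
\{[U]^*\beta\}=(2\pi i\cdot2i\rho_U\,uv)^{t+1}u^{r_1}v^{r_2}f^\circ(u^2z_1+v^2z_2)\int_0^1x^t(1-x)^{b-t}dx.
\]
It remains to note that $r_1+t+1=k-m$ and $r_2+t+1=k-l$.
\end{proof}

\subsection{Rankin's method}
Define a Dirichlet series by
\[
\mathcal D(s)=\sum_{r,u,v}\frac{c_f(r)\,c_g(ru^2)\,c_h(rv^2)\,(\chi_f\chi_h)(u)u^{k+m-2}\,(\chi_f\chi_g)(v)v^{k+l-2}}{(ru^2v^2)^s},
\]
where $r,u,v$ run over the positive integers prime to $N$ with $(u,v)=1$.

\begin{proposition}\label{unfold}
For large $\mathrm{Re}(s)$, we have
\[
I(E(\beta,s)|_Z)=\frac{(-1)^{t+1}B(t+1,b-t+1)\,B(s+t+l,s+t+m)\,\Gamma(s+n)}{(4\pi)^s\,\Pi_g\Pi_h}\,\mathcal D(s+n).
\]
\end{proposition}
\begin{proof}
All sums and integrals below converge absolutely for large $\mathrm{Re}(s)$. The form $E(\beta,s)|_Z$ is the sum of the restrictions of $\gamma^*(\rho^s\beta)$ over $\gamma\in(\Gamma\cap J)\backslash\Gamma[U_0]$. By taking last rows, these cosets correspond to the primitive vectors
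\[
(c_1,c_2,d_1,d_2)\equiv(0,0,-1,1)\bmod N.
\]
Here we use that a principal congruence subgroup of $\Sp_4(\Z)$, or of $\SL_2(\Z)$, is transitive on the primitive vectors in a congruence class.

The subgroup $\Gamma_1(N)^2\subset\SL_2\times\SL_2\subset\Sp_4$ acts on the non-zero vectors $(c_1,d_1)$ and $(c_2,d_2)$ separately. Its orbits are therefore classified by
\[
u=\gcd(c_2,d_2),\qquad v=\gcd(c_1,d_1),
\]
which are coprime to each other and to $N$. Given such $u,v$, choose $U\in\Gamma_0(N)$ with first row $(u,v)$. Let $\langle d\rangle\in\Gamma_0(N)$ have lower right entry congruent to $d$, and put
\[
\gamma_{u,v}=(\langle uv\rangle,1)\cdot[U]\cdot(\langle v\rangle,\langle u\rangle)^{-1}.
\]
Modulo $N$, its lower left block is zero and its upper left block is
\[
\begin{pmatrix}(uv)^{-1}&0\\0&1\end{pmatrix}\begin{pmatrix}u&v\\0&u^{-1}\end{pmatrix}\begin{pmatrix}v&0\\0&u\end{pmatrix}=U_0.
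\]
So $\gamma_{u,v}$ lies in $\Gamma[U_0]$, and it represents the orbit $(u,v)$.

The first factor of $\gamma_{u,v}$ multiplies $\rho^s\beta$ by $\chi_f(uv)$. We remove the last factor by a change of variables in (\ref{functional}), which multiplies $\ov{g^*h^*}$ by $\chi_g(v)\chi_h(u)$. After this change, the stabilizer is that of $(0,0,-v,u)$, namely the group of integral translations of $z_1$ and $z_2$. Hence the orbit contributes to the integral in (\ref{functional}) the quantity
\[
(\chi_f\chi_h)(u)(\chi_f\chi_g)(v)\int_{(\Z\backslash\HH)^2}\rho_U^s\,\{[U]^*\beta\}\,\ov{g^*(z_1)h^*(z_2)}\,y_1^{l-2}y_2^{m-2}\,dx_1dy_1dx_2dy_2.
\]
We insert Lemma~\ref{term}. Integration of $f^\circ(u^2z_1+v^2z_2)\ov{g^*(z_1)h^*(z_2)}$ over $x_1$ and $x_2$ gives
\[
\sum_{(r,N)=1}c_f(r)c_g(ru^2)c_h(rv^2)\,e^{-4\pi r(u^2y_1+v^2y_2)}.
\]
The substitution $u^2y_1=xy$, $v^2y_2=(1-x)y$, with $0<x<1$ and $y>0$, gives
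\begin{multline*}
\int_0^\infty\!\!\int_0^\infty e^{-4\pi r(u^2y_1+v^2y_2)}\rho_U^{s+t+1}y_1^{l-2}y_2^{m-2}\,dy_1dy_2\\
=u^{-2(s+t+l)}v^{-2(s+t+m)}B(s+t+l,s+t+m)\frac{\Gamma(s+n)}{(4\pi r)^{s+n}}.
\end{multline*}
The total exponent of $u$ is $k-m-2(s+t+l)=k+m-2-2(s+n)$, and likewise that of $v$ is $k+l-2-2(s+n)$. The total exponent of $4\pi$ is $(l+m-2)+(t+1)-(s+n)=-s$. Summing over the orbits proves the formula.
\end{proof}

\subsection{The Euler product}
A superscript $(N)$ means that the Euler factors at primes dividing $N$ are omitted. The next lemma is a classical form of the unramified computation in \cite[Part B]{GPSR}.

\begin{lemma}\label{euler}
We have
\[
\mathcal D(s)=\frac{L^{(N)}(f\times g\times h,s)}{L^{(N)}(\Sym^2f\otimes\chi_g\chi_h,\,2s+2-l-m)}.
\]
\end{lemma}
\begin{proof}
Both sides are Euler products. For $p\nmid N$, let $A_f,A_g,A_h$ be diagonal matrices whose entries are the roots of the three Hecke polynomials. Write $s_r(A)$ for the trace of $\Sym^rA$, so that $c_\phi(p^r)=s_r(A_\phi)$. With $x=p^{-s}$, we have to prove that
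\begin{multline*}
\sum_{\substack{r,i,j\geq0\\ ij=0}}s_r(A_f)s_{r+2i}(A_g)s_{r+2j}(A_h)\det(A_fA_h)^i\det(A_fA_g)^j\,x^{r+2i+2j}\\
=\frac{\det(1-x^2\det(A_gA_h)\,\Sym^2A_f)}{\det(1-x\,A_f\otimes A_g\otimes A_h)}.
\end{multline*}
By homogeneity, we may assume that the three determinants are $1$. Then $A=A_g\otimes A_h$ lies in $\mathrm{SO}_4(\C)$. Littlewood's identity (\cite[Chapter XI]{Li}) states that
\[
\frac{(1-x_1^2)(1-x_1x_2)(1-x_2^2)}{\det(1-x_1A)\det(1-x_2A)}=\sum_{\lambda}s_\lambda(x_1,x_2)\,o_\lambda(A).
\]
Here $\lambda$ runs over partitions with at most two parts, $s_\lambda$ is the Schur polynomial, and $o_\lambda$ is the irreducible character of $\mathrm O_4(\C)$ attached to $\lambda$. Take for $x_1,x_2$ the eigenvalues of $xA_f$. For $\lambda=(r+i,i)$, we have $s_\lambda=s_r(A_f)x^{r+2i}$ and
\[
o_\lambda(A)=\begin{cases}s_r(A_g)s_r(A_h)&i=0,\\ s_{r+2i}(A_g)s_r(A_h)+s_r(A_g)s_{r+2i}(A_h)&i>0.\end{cases}
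\]
This is the required identity.
\end{proof}

\section{The regulator formula}
We need the theorem of Sturm on symmetric squares (\cite{St}, \cite{Schm}; we use the normalization of \cite[Section 2.2]{LZ}). It states that if $\psi$ is a Dirichlet character with values in $K$, and $j$ is an integer with $k<j\leq2k-2$ and $\psi(-1)=(-1)^j$, then
\begin{equation}\label{sturm}
L(\Sym^2f\otimes\psi,j)\sim(2\pi i)^{2(j-k+1)}\,G(\chi_f\psi)^2\,\Pi_f .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\widetilde M$ be the extension attached to $X$. Put $j=2n+2-l-m=k+b+1$. Since $n>w/2+1$ and $j>k$, both Euler products in Lemma~\ref{euler} converge absolutely for $\mathrm{Re}(s)\geq n$. Their missing factors at $s=n$ belong to $K^\times$, because the reciprocal roots of these factors have absolute value at most $p^{w/2}$ and $p^{k-1}$, respectively. By Proposition~\ref{eis}, the identity of Proposition~\ref{unfold} continues to $s=0$. There the beta and gamma factors are positive rational numbers. Theorem~\ref{coefficient} now gives
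\[
R(X)\sim\frac{L(M,n)}{\Pi_g\Pi_h\,L(\Sym^2f\otimes\chi_g\chi_h,j)}.
\]
We have $j\leq2k-2$ because $b\leq a$, and $(\chi_g\chi_h)(-1)=(-1)^{l+m}=(-1)^j$. Thus (\ref{sturm}) applies, and
\[
R(X)\sim\frac{L(M,n)}{(2\pi i)^{2b+4}\,G(\chi_f\chi_g\chi_h)^2\,\Pi_f\Pi_g\Pi_h}.
\]
By Proposition~\ref{cplus}, this says that $c^+(\widetilde M)\sim L(M,n)$. Every component of $L(M,n)$ is a convergent Euler product, hence non-zero. So the regulator generates $\mathcal H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The periods of Nori motives lie in $\mathcal P[1/\pi]$ (\cite[Chapters 11 and 12]{HM}), which gives (1). For (2), write $M=M'\oplus M''$ with $M'=M(f)\otimes\Sym^2M(g)$ and $M''=M(f)\otimes\det M(g)$. We have $L(M'',n)=L(f\otimes\chi_g,n-l+1)$. This value is non-zero, and it is critical by (\ref{range}). Deligne's conjecture is known for it (\cite[Section 7]{De79}), so $L(M'',n)\sim c^+(M''(n))$. Since $c^+$ is multiplicative in exact sequences, the quotient $\widetilde M/M''(n)$ is the required extension.
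\end{proof}

\begin{remark}\label{integral}
Beilinson's conjecture also asks that the extension be integral. Let $p\neq\ell$ be primes, let $I_p$ be an inertia group at $p$, and let $s_p\leq3$ be the number of forms among $f,g,h$ whose local component at $p$ is special. The obstruction to splitting the $\ell$-adic realization of (\ref{ext}) over $I_p$ is a Frobenius invariant element of
\[
H^1(I_p,M_\ell(n))=M_\ell(n-1)_{I_p}.
\]
The Frobenius weights of this space are at most $s_p-b$. Hence the extension splits over $I_p$ whenever $b>s_p$. This covers all $p\neq\ell$ if $2n\geq w+6$, or if none of the forms has a special local component, for instance in level one. We have not examined the remaining cases, nor the condition at $p=\ell$.
\end{remark}

\end{document}
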